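\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lmm}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\LL{\mathbb{L}}
\def\HH{\mathcal{H}}
\def\BB{\mathcal{B}}
\def\SS{\mathcal{S}}
\def\db{\partial_{\bar z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mass}{mass}
\numberwithin{equation}{section}

\title{Treves' local solvability conjecture\\ and quasianalyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z=x+i\Phi(x,t)$, $t\in\R^n$, be a first integral of a locally integrable structure of corank one. Treves conjectured that the associated complex is locally solvable in degree $q$ if the fibres of $Z$ have locally trivial homology in dimension $q-1$. We decide this conjecture for every $n$, every $q$ and every Denjoy--Carleman class of functions $\Phi$. It holds if and only if the class is quasianalytic, or $n\le3$, or $q\in\{1,n\}$. In the remaining cases we construct a tube structure of the given class whose fibres are all balls and which is not solvable even in distributions. The published sufficiency theorem for smooth structures is therefore incorrect for $n\geq 4$ and $2\le q\le n-1$.
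\end{abstract}

\section{Introduction}

A complex vector field in the plane with a first integral $Z$ is locally solvable when the fibres of $Z$ are connected. In \cite{T2}, Treves proposed a generalization to systems of $n$ vector fields in $\R^{n+1}$: solvability in degree $q$ should be governed by the homology of the fibres in dimension $q-1$. Cordaro and Treves proved that the homological condition is necessary \cite{CoT}. Its sufficiency was proved by Mendoza and Treves for $q=1$ \cite{MT}, and by Cordaro and Hounie for $q=n$ \cite{CH1}. Chanillo and Treves treated real analytic structures in all degrees \cite{CT1}, and a proof for all smooth structures was published by Cordaro and Hounie \cite{CH2}.

To pass from homology to solutions, one needs primitives of exact forms with bounds that are polynomial in the scale. Such bounds are the subject of \cite{CT2} and of the appendix of \cite{CT1}. Mantuano observed that the lemma of \cite{T1} used in \cite{CT2} is false, and she replaced it by an exponential estimate (\cite{Ma}, Section 4.1). An exponential loss is too large for solvability. One may therefore ask in which degrees, and for which regularity of $Z$, the conjecture is true.

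Theorem \ref{main} gives the complete answer. If $n\le3$ or $q\in\{1,n\}$, smoothness is enough. For $n\ge4$ and $2\le q\le n-1$,
\begin{center}
\emph{the conjecture holds in a Denjoy--Carleman class\\ if and only if the class is quasianalytic.}
\end{center}
The negative part contradicts the main theorem of \cite{CH2}. We believe that the estimate just mentioned is the cause, but we have not traced it through that paper, and our proofs use none of the sufficiency results above.

The positive part combines a Baouendi--Treves approximation \cite{BT} with two steps of Weil's \v{C}ech--de Rham argument, carried out with control of the norms as in \cite{CT2} and \cite{Ma}. In the quasianalytic case the polynomial bounds come from o-minimality \cite{RSW}. The negative part uses a hyperbolic monodromy to produce exponentially large fillings, a mechanism known from hyperbolic $3$-manifolds \cite{BD,Ru}. The difficulty is that cutting off at a small scale can be arbitrarily expensive in a class that is almost quasianalytic. We avoid this by encoding the monodromy in a fixed trigonometric polynomial. Running through $D$ periods then costs $e^{o(D)}$ in the class, while the fillings grow exponentially in $D$.

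Section \ref{sec2} contains the definitions and two Poincar\'e lemmas with bounds. The main theorem is stated and proved in Section \ref{sec3}, and Section \ref{sec4} gives two consequences. The proofs of three technical lemmas are collected in the appendix.

\section{Settings}\label{sec2}

\subsection{The complex and the homological condition}

Let $\Phi(x,t)$ be real and smooth near $0\in\R\times\R^n$, with $\Phi(0)=\Phi_x(0)=0$. Set
$$Z=x+i\Phi,\qquad L_j=\partial_{t_j}-Z_{t_j}Z_x^{-1}\partial_x .$$
By a $q$-form we mean an expression $f=\sum_{|J|=q}f_J(x,t)\,dt_J$. The operator $\LL f=\sum_j dt_j\wedge L_jf$ satisfies $\LL^2=0$ and $\LL Z=0$. If $F(z,t)$ is a form in $t$ with a parameter $z\in\C$, then
\begin{equation}\label{chain}
\LL\big(F(Z,t)\big)=(d_tF)(Z,t)+\LL\bar Z\wedge(\db F)(Z,t).
\end{equation}

\begin{dfn}
Let $1\le q\le n$. The complex is \textbf{solvable in degree $q$} if every open neighbourhood $U$ of $0$ contains another one, $V$, such that every smooth $\LL$-closed $q$-form on $U$ equals $\LL u$ on $V$ for some smooth $u$.

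\textbf{Condition $(P_{q-1})$} holds if every $U$ contains a $V$ such that, for every regular value $z$ of $Z$, the map
$$\tilde H_{q-1}(Z^{-1}(z)\cap V;\C)\to\tilde H_{q-1}(Z^{-1}(z)\cap U;\C)$$
is zero.
\end{dfn}

After a dilation in $t$ we can fix $r_0\le1/2$ such that $|\Phi_x|\le1/10$ and $|\nabla_t\Phi|\le1$ for $|x|,|t|\le r_0$. The \emph{slabs} of $\Phi$ are the sets
$$\{t:\ |t|\le R,\ a\le\Phi(x,t)\le b\},\qquad |x|,R\le r_0,\quad a\le b .$$

\begin{lmm}\label{slab}
Let $B'\subset B$ be open balls, let $\phi:B\to\R$ be smooth, and let $a<b$ be regular values. If the inclusion $B'\subset B$ induces zero on $\tilde H_j$ of both $\{\phi=a\}$ and $\{\phi=b\}$, then it induces zero on $\tilde H_j(\{a\le\phi\le b\})$.
\end{lmm}
\textbf{Proof}: in either ball, the Mayer--Vietoris sequence gives a natural isomorphism
$$\tilde H_j(\{a\le\phi\le b\})\cong\tilde H_j(\{\phi\ge a\})\oplus\tilde H_j(\{\phi\le b\}).$$
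If the set on the left is empty, all three groups vanish. The same isomorphism for the intervals $[a,a]$ and $[b,b]$ shows that the inclusion induces zero on each summand. $\square$

\subsection{Denjoy--Carleman classes}\label{DC}

Let $1=M_0\le M_1\le\dots$ be logarithmically convex, and put $m_k=k!M_k$. Define
$$\|g\|_A=\sup_{\alpha}\frac{\sup|\partial^\alpha g|}{A^{|\alpha|}m_{|\alpha|}} .$$
The class $C^M$ consists of the functions for which, locally, some norm $\|g\|_A$ is finite. It is quasianalytic if and only if $\sum m_{k-1}/m_k=\infty$. In that case, by \cite{RSW}, the restrictions of $C^M$ functions to compact boxes are definable in a polynomially bounded o-minimal structure. In such a structure, every positive definable function of $\eps>0$ is at least $\eps^N$ for some $N$ and all small $\eps$.

Suppose now that $C^M$ is not quasianalytic. Then $M_k^{1/k}\to\infty$, so for every $A>0$
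\begin{equation}\label{subexp}
\sup_k\frac{D^k}{A^km_k}=e^{o(D)}\qquad(D\to\infty).
\end{equation}
Leibniz' rule gives $\|gh\|_{A+B}\le\|g\|_A\|h\|_B$. Let $\BB$ be the algebra of functions with $\|g\|_A<\infty$ for all $A>0$. It is stable under affine changes of variables.

The algebra $\BB$ contains non-negative bump functions with arbitrarily small support. Indeed, convolve the normalized indicator functions of intervals of lengths $a_k$, where $\sum a_k<\infty$ and $a_km_k/m_{k-1}\to\infty$ (\cite{Ho}, Theorem 1.3.5). Products, convolutions and primitives of these bumps give the usual cut-off and step functions in $\BB$.

\subsection{Primitives with polynomial bounds}

We write $B_R$ for the open ball of radius $R$ about $0$, and $S^\eps$ for the open $\eps$-neighbourhood of a set $S$. The radial homotopy operator of $\R^n$ is denoted by $\HH$, so that $d\HH+\HH d=1$ in positive degrees.

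\begin{dfn}
A family $\SS$ of compact subsets of $\bar B_{1/2}\subset\R^n$ is \textbf{tame in degree $p$} if there are constants $\eps_0,C_k,N_k$ with the following property. For $S\in\SS$ and $0<\eps<\eps_0$ there is a linear map $T$, from exact $p$-forms on $S^\eps$ with bounded derivatives to smooth $(p-1)$-forms on $\R^n$, such that $dTg=g$ at the points of $S$ and
$$\|Tg\|_{C^k(B_1)}\le C_k\,\eps^{-N_k}\|g\|_{C^{N_k}(S^\eps)}\qquad(k\ge0).$$
\end{dfn}

\begin{lmm}\label{easy}
The family of all compact subsets of $\bar B_{1/2}$ is tame in each positive degree $p\in\{1,n-1,n\}$.
\end{lmm}

\begin{lmm}\label{omin}
A family that is definable in a polynomially bounded o-minimal structure is tame in every degree $p\geq1$.
\end{lmm}

Both lemmas are proved in Appendix \ref{appP}.

\section{The range of validity of the conjecture}\label{sec3}

We can now state the main result. The class refers only to $\Phi$; data and solutions are $C^\infty$.

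\begin{thm}\label{main}
Let $\mathcal C$ be $C^\infty$ or a Denjoy--Carleman class, and let $1\le q\le n$. The following are equivalent.
\begin{enumerate}
\item[(a)] For every $\Phi\in\mathcal C$, condition $(P_{q-1})$ implies solvability in degree $q$.
\item[(b)] The class $\mathcal C$ is quasianalytic, or $n\le3$, or $q\in\{1,n\}$.
\end{enumerate}
If $n\ge4$ and $\mathcal C$ is not quasianalytic, a single $\Phi(t)\in\mathcal C$ has both properties below.
\begin{itemize}
\item In each member of a basis of neighbourhoods of $0$, all non-empty fibres of $Z$ are diffeomorphic to open balls.
\item For every $2\le q\le n-1$, some smooth $\LL$-closed $q$-form $f$ on $\R^{1+n}$ admits no distribution solution of $\LL u=f$ in any neighbourhood of $0$.
\end{itemize}
\end{thm}

Section \ref{pos} constructs solutions when the slabs are tame. Section \ref{constr} builds the counterexample, and Section \ref{neg} shows that it is not solvable.

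\subsection{From the homology of the fibres to solutions}\label{pos}

\begin{prp}\label{suff}
Suppose that $(P_{q-1})$ holds and that the slabs of $\Phi$ are tame in degree $q$ and, if $q\ge2$, in degree $q-1$. Then the complex is solvable in degree $q$.
\end{prp}

Fix $U$, and choose $r\le r_0/2$ with $\{|x|,|t|\le2r\}\subset U$. Then choose $\rho\le r/2$ so that
$$|\Phi|\le r/4\ \text{ for }|x|\le2r,\ |t|\le2\rho,\qquad |Z|\le r/20\ \text{ for }|x|,|t|\le\rho .$$
Let $f$ be a smooth $\LL$-closed $q$-form on $U$. We first split $f$ into exact pieces.

\begin{lmm}\label{split}
There are smooth $(q-1)$-forms $v_j(z,t)$ on $\{|z|<r/10\}\times B_{2\rho}$, holomorphic in $z$, such that the forms $g_j=d_tv_j$ satisfy:
\begin{enumerate}
\item[(i)] $f=\sum_{j\ge0}g_j(Z,t)$ for $|x|,|t|<\rho$;
\item[(ii)] for every $k$, each $t$-derivative of $g_j$ is $O(2^{-jk})$ on the set where $|z-Z(x,t)|\le13\cdot2^{-j}$ for some $|x|\le r$.
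\end{enumerate}
\end{lmm}
\textbf{Proof}: put
$$\varphi(\xi)=\exp(-\xi^2e^{-1/\xi^2}),\qquad \varphi_k(\xi)=\frac{\varphi(\xi/2)-\varphi(\xi)}{(i\xi)^k}.$$
In the sectors $|\arg(\pm\xi)|\le\pi/6$, the function $\varphi-1$ is flat at $0$ and $\varphi$ has Gaussian decay. The inverse Fourier transforms $K$, $K_k$ of $\varphi$, $\varphi_k$ are therefore entire. Rotating the line of integration shows that they decrease rapidly in $\Sigma=\{|\mathrm{Im}\,w|\le|\mathrm{Re}\,w|/2\}$. Moreover $\int_\R K=1$ and $K_k^{(k)}(w)=2K(2w)-K(w)$.

For an entire function $F$ and a form $a$ with compact support in $y$, set
$$I_\eps^Fa(z,t)=\eps^{-1}\int F\Big(\frac{z-Z(y,t)}{\eps}\Big)a(y,t)\,Z_y(y,t)\,dy .$$
With $X=Z_y^{-1}\partial_y$, integration by parts gives
\begin{equation}\label{parts}
\partial_{t_j}I^F_\eps a=I^F_\eps L_ja,\qquad I_\eps^{F'}a=\eps\,I_\eps^FXa .
\end{equation}
Let $\chi(y)$ be supported in $(-2r,2r)$ and equal to $1$ on $[-r,r]$. Put $G_\eps=I^K_\eps(\chi f)$.

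On the support of $\chi'$, the point $z-Z(y,t)$ lies in $\Sigma$ and has modulus at least $9r/10$. Hence $d_tG_\eps=I^K_\eps(\LL\chi\wedge f)$ is $O(\eps^\infty)$ with all its $t$-derivatives. The same then holds for $G_\eps-d_t\HH G_\eps$.

Suppose that $|z-Z(x,t)|\le13\eps$. Then $(z-Z(y,t))/\eps$ lies in $\Sigma$ when $|x-y|\ge50\eps$, and is bounded otherwise. So the kernel of $I_\eps^{K_k}$ is bounded in $L^1(dy)$, uniformly in $\eps$. By (\ref{parts}),
$$G_{\eps/2}-G_\eps=\eps^kI_\eps^{K_k}X^k(\chi f)=O(\eps^k),$$
and likewise for the $t$-derivatives.

Finally, substitute $y=x-\eps s$. Dominated convergence and Cauchy's theorem give
$$G_\eps(Z(x,t),t)\to f(x,t)\int_\R K(sZ_x)Z_x\,ds=f(x,t).$$
We take $v_0=\HH G_1$ and $v_j=\HH(G_{2^{-j}}-G_{2^{1-j}})$ for $j\geq 1$. $\square$

\medskip
\noindent\textbf{Proof of Proposition \ref{suff}}: apply $(P_{q-1})$ to $\{|x|,|t|<\rho\}$. We may take the resulting neighbourhood to be $\{|x|,|t|<\rho'\}$. Let $V=\{|x|,|t|<\rho'/2\}$.

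Call a quantity \emph{negligible} if each of its $C^k$ norms is $O(2^{-jN})$ for every $N$, uniformly in any other indices. It suffices to solve $\LL u_j=g_j(Z,t)$ on $V$ with $u_j$ negligible. For any finite number of indices we can take $u_j=v_j(Z,t)$. So let $\eps=2^{-j}$ be small and write $g=g_j$.

Let $z_\alpha=x_\alpha+iy_\alpha$ run through $\eps\mathbb Z+i\eps\mathbb Z$. Let $\chi_\alpha$ be a partition of unity subordinate to the discs $|z-z_\alpha|<\eps$, with $k$-th derivatives $O(\eps^{-k})$. We keep only the discs that meet $Z(V)$. Set
\begin{align*}
S_\alpha&=\{|t|\le\rho:\ |\Phi(x_\alpha,t)-y_\alpha|\le10\eps\},\\
S'_\alpha&=\{|t|\le\rho'/2:\ |\Phi(x_\alpha,t)-y_\alpha|\le2\eps\}.
\end{align*}
If $(x,t)\in V$ and $Z(x,t)\in\supp\chi_\alpha$, then $t\in S'_\alpha$.

\smallskip
\textbf{First step: local primitives.} For $|z-z_\alpha|<2\eps$, the form $g(z,\cdot)$ is exact and negligible on $S_\alpha^\eps$, by Lemma \ref{split}. Let $w_\alpha(z,\cdot)=Tg(z,\cdot)$, where $T$ is the operator for $S_\alpha$. Since $T$ is linear and bounded, $w_\alpha$ is holomorphic in $z$. By Cauchy's estimates it is negligible on $\{|z-z_\alpha|<\eps\}\times B_1$. It satisfies $d_tw_\alpha=g$ on $S_\alpha$.

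\smallskip
\textbf{Second step: differences.} Let $|z_\alpha-z_\beta|<2\eps$. By the theorems of Sard and Fubini, there are regular values $x'+ia$ and $x'+ib$ of $Z$ with
$$|x'-x_\alpha|<\eps,\qquad 4\eps<y_\alpha-a<5\eps,\qquad 4\eps<b-y_\alpha<5\eps .$$
The set $A=\{t:a\le\Phi(x',t)\le b\}$ satisfies
$$(S'_\alpha)^\eps\subset A\cap B_{\rho'},\qquad A\cap B_\rho\subset\mathrm{int}(S_\alpha\cap S_\beta).$$
The form $w_\beta-w_\alpha$ is closed near $A\cap B_\rho$. By Lemma \ref{slab}, it vanishes on all reduced $(q-1)$-cycles of $(S'_\alpha)^\eps$.

If $q\ge2$, it is therefore exact there. Tameness gives a negligible $h_{\alpha\beta}(z,t)$ with $d_th_{\alpha\beta}=w_\beta-w_\alpha$ on $S'_\alpha$. If $q=1$, it coincides on $S_\alpha'$ with a negligible function $c_{\alpha\beta}(z)$. When $S'_\alpha$ is empty, we take these to be zero.

\smallskip
\textbf{Third step: gluing.} Let $w=\sum\chi_\alpha w_\alpha$. At the points $(Z(x,t),t)$ with $(x,t)\in V$, we have
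$$d_tw=g,\qquad \db w=\sum_{\alpha,\beta}\chi_\alpha\,\db\chi_\beta\,(w_\beta-w_\alpha).$$
If $q\ge2$, put $h=\sum\chi_\alpha\,\db\chi_\beta\,h_{\alpha\beta}$, so that $d_th=\db w$ at these points. Define
$$u_j=w(Z,t)+\LL\bar Z\wedge h(Z,t).$$
If $q=1$, put $c=\sum\chi_\alpha\,\db\chi_\beta\,c_{\alpha\beta}$, which is supported in a fixed disc. Define
$$u_j=w(Z,t)-\Big(c*\frac1{\pi z}\Big)(Z).$$
In both cases $u_j$ is negligible, and (\ref{chain}) gives $\LL u_j=g(Z,t)$. $\square$

\subsection{Construction of the counterexample}\label{constr}

In this section and the next, $n\ge4$ and $C^M$ is not quasianalytic. Let $\lambda=(3+\sqrt5)/2$, and let $\tau(\sigma,y)=(\sigma+1,y)$ act on $\R\times\R^{n-1}$. The following lemma is proved in Appendix \ref{appM}.

\begin{lmm}\label{model}
Let $1\le p\le n-3$ and $\mu>0$. There are $R>0$ and a real function $P(\sigma,y)$, polynomial in $\cos2\pi\sigma$, $\sin2\pi\sigma$ and $y$, with the following properties.
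\begin{enumerate}
\item[(a)] At each point of $\R\times\bar B_{R+1}$, either $2|P_\sigma|<\mu|P|$, or $|y|<R$ and $\nabla_yP\ne0$. In particular, the zero set $W$ of $P$ in this cylinder is a bundle over $\R$ with compact fibres $W_\sigma\subset B_R$.
\item[(b)] There is a closed real $p$-form $\omega$ on $W$ that is not exact on $W_0$ and satisfies $\tau^*\omega=\lambda\omega$.
\end{enumerate}
\end{lmm}

Chains will be smooth singular chains with real coefficients. The mass of a chain is the sum of the volumes of its simplices, weighted by the absolute values of the coefficients. Write $t=(t_1,t')$ and $Q_j=\{|t_1|,|t'|<2^{-j}\}$. Fix a sequence $(p_j)_{j\ge1}$ that takes each value in $\{1,\dots,n-3\}$ infinitely often.

\begin{lmm}\label{Phi}
There is a real $\Phi\in C^M(\R^n)$, with $\Phi(0)=0$ and bounded derivatives, whose non-empty level sets in each $Q_j$ are diffeomorphic to open balls. Moreover, for each $j$ there are numbers $c$ and $\xi\ge4j$, a $p_j$-form $\theta$ and a $(p_j+1)$-chain $\Gamma$, both supported in $B_{2^{2-j}}$, such that:
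\begin{enumerate}
\item[(i)] $|\Phi-c|\le1/\xi$ on $\Gamma$, $\ \mass\partial\Gamma\le\xi$ and $\mass\Gamma\le e^{\sqrt\xi}$;
\item[(ii)] on $\supp\theta$ we have $0\le\Phi-c\le1/2$ and, for $|\alpha|\le j$,
$$|\partial^\alpha\theta|\le e^{\sqrt\xi},\qquad|\partial^\alpha d\theta|\le\xi\,e^{\xi(\Phi-c)/2};$$
\item[(iii)] $\theta$ is closed within distance $2/\xi$ of $\partial\Gamma$, and $\int_{\partial\Gamma}\theta=\xi^j$.
\end{enumerate}
\end{lmm}
\textbf{Proof}: in the first two steps $j$ is fixed, and constants may depend on $j$ but not on the large integer $D$. Put
$$\mu=\frac{\log\lambda}{7j},\qquad \xi=e^{7\mu D},$$
so that $\xi^j=\lambda^D$. Apply Lemma \ref{model} with $p=p_j$.

\smallskip
\textbf{First step: one block.} Choose $\kappa(y)\ge0$ in $\BB$, supported in $B_{R+1}$ and equal to $1$ on $B_R$. The function $F=\kappa P^2$ satisfies
\begin{equation}\label{drift}
\nabla_yF=0\ \Longrightarrow\ \mu F+F_\sigma\ge0 .
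\end{equation}
Indeed, the first alternative in (a) gives $|F_\sigma|\le\mu F$. Under the second, $\nabla_yF=0$ forces $P=0$, and so $F=F_\sigma=0$.

Choose two further functions in $\BB$:
\begin{itemize}
\item $\chi(s)\in[0,1]$ is supported in $[0,4]$, is non-decreasing on $[0,1]$, and equals $1$ on $[1,3]$;
\item $h_0(s)$ is non-decreasing, vanishes for $s\le2$, has derivative $1$ on $[9/4,4]$, and is constant for $s\ge5$.
\end{itemize}
With $\Lambda=1+\sup|\chi'|\sup F$, define
$$\psi(s,y)=\chi(s)e^{\mu Ds}F(Ds,y)+\Lambda e^{4\mu D}h_0(s).$$
Then
\begin{equation}\label{mono}
\nabla_y\psi=0\ \Longrightarrow\ \psi_s\ge0 .
\end{equation}
If $\chi(s)=0$, this holds because $\chi'(s)=0$. Otherwise (\ref{drift}) gives $\psi_s\ge\chi'e^{\mu Ds}F+\Lambda e^{4\mu D}h_0'$, and $\chi'$ can be negative only on $[3,4]$, where $h_0'=1$.

The affine map
$$A(s,y)=2^{-j}\big(1+s/5,\ y/(R+1)\big)$$
sends $[0,5]\times B_{R+1}$ onto $I_j\times B_{2^{-j}}$, where $I_j=[2^{-j},2^{1-j}]$. Put
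$$\Phi_j=e^{-6\mu D}\,\psi\circ A^{-1}.$$
The first term of $\psi$ is a finite sum of terms $e^{\zeta Ds}b(s,y)$. Here $\mathrm{Re}\,\zeta=\mu$, the function $b\in\BB$ is supported in $0\le s\le4$, and neither $\zeta$ nor $b$ depends on $D$. So (\ref{subexp}) gives $\|\Phi_j\|_1\le e^{-2\mu D+o(D)}$. For large $D$ we get
\begin{equation}\label{norm}
\|\Phi_j\|_1\le4^{-j},\qquad \xi\ge4j .
\end{equation}

\smallskip
\textbf{Second step: the chain and the form.} We work in the coordinates $(\sigma,y)$, with $\sigma=Ds$. Passing to the coordinates $t=A(s,y)$ changes the estimates only by constants and powers of $D$.

Choose a $p$-cycle $\gamma$ in $W_0$ with $\int_\gamma\omega=1$. Choose also a $\tau$-invariant vector field on $W$ that projects to $-\partial_\sigma$. Let $\tau^{2D}\gamma$ flow along this field until it reaches $W_0$, and cone off the resulting cycle in $\{0\}\times B_R$. This gives a chain $\Gamma$ with $\partial\Gamma=\tau^{2D}\gamma$. By periodicity, $\mass\Gamma\le C^D$ and $\mass\partial\Gamma\le C$. The function $\psi$ vanishes on $\Gamma$.

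Extend $\omega$ by means of a $\tau$-invariant tubular neighbourhood of $W$ and a $\tau$-invariant cut-off. We obtain a form $\Omega$ that is supported in $\R\times B_R$, is closed near $W$, and satisfies $\tau^*\Omega=\lambda\Omega$. By periodicity there is $c_0\in(0,1/4)$ such that $F\ge c_0$ on $\supp d\Omega$. Let $g$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$\theta=\lambda^{-D}g(\sigma-D)\,g(3D-\sigma)\,\Omega .$$
This form is closed on a neighbourhood of $\partial\Gamma$ of fixed width, and $\int_{\partial\Gamma}\theta=\lambda^D$. This gives (iii) for large $D$.

The derivatives of $\theta$ of order at most $j+1$ are $O(\lambda^{2D})$ everywhere, and $O(1)$ for $\sigma\le D+1$. Every other point of $\supp d\theta$ has $1\le s\le3$, and either lies in $\supp d\Omega$ or has $s\ge5/2$. At such a point $\psi\ge c_0$, and so $\xi\Phi_j\ge c_0e^{\mu D}$.

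Hence, for large $D$, the mass bounds in (i) hold, and the derivative bounds in (ii) hold with $\Phi_j$ in place of $\Phi-c$. We fix such a $D$, satisfying (\ref{norm}) as well, and write $\xi_j$ for the corresponding $\xi$.

\smallskip
\textbf{Third step: summation.} Choose $h(t_1)$ with $\|h\|_1\le1$, $h(0)=0$ and $h'>0$ off $0$, whose oscillation on each $I_j$ is at most $1/\xi_j$. Such a function is a sum, with small positive coefficients, of step functions in $\BB$ whose derivatives have locally finite supports in $\R\setminus\{0\}$. Put
$$\Phi=h(t_1)+\sum_j\Phi_j .$$
Then $\|\Phi\|_1\le2$. Over $I_j$, the other blocks are constant. With $c=\Phi(2^{-j},0)$ we therefore have
$$\Phi_j\le\Phi-c\le\Phi_j+1/\xi_j\qquad\text{on }I_j\times\R^{n-1}.$$
This completes the proof of (i) and (ii).

\smallskip
\textbf{Fourth step: the level sets.} By (\ref{mono}) and the inequality $h'>0$, the function $\Phi$ has no critical point with $t_1>0$. Cut $Q_j\cap\{t_1>0\}$ along the slices $s=9/2$ of the blocks $i>j$. Near the boundary of each resulting cylinder, $\Phi$ is a function of $t_1$ alone with positive derivative.

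The field $\nabla\Phi/|\nabla\Phi|^2$ is thus tangent to the lateral boundary, and $\Phi$ increases at unit speed along it. Every trajectory must enter through the left end and leave through the right end. The flow identifies every level set in the cylinder with an end, which is a ball. Different cylinders carry different levels, except on their common ends, and all these levels are positive. For $t_1\le0$ we have $\Phi=h(t_1)\le0$, and the level sets are flat balls. $\square$

\subsection{Failure of solvability}\label{neg}

\begin{prp}\label{fail}
Let $\Phi$ be given by Lemma \ref{Phi} and let $2\le q\le n-1$. There is a smooth $\LL$-closed $q$-form $f$ on $\R^{1+n}$ such that $\LL u=f$ has no distribution solution near $0$.
\end{prp}
\textbf{Proof}: suppose not. We use the classical category argument of H\"ormander. In the Fr\'echet space of smooth $\LL$-closed $q$-forms, let $E_k$ be the set of $f$ such that
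$$\Big|\int f\wedge v\wedge dx\Big|\le k\|\LL v\|_{C^k}$$
for all test $(n-q)$-forms $v$ supported in the ball of radius $1/k$. These sets are closed, convex and symmetric. Integration by parts shows that they cover the space. By Baire's theorem, one of them is a neighbourhood of zero. So there are $C$, $N$ and a neighbourhood $V$ of the origin such that
\begin{equation}\label{apriori}
\Big|\int f\wedge v\wedge dx\Big|\le C\|f\|_{C^N}\|\LL v\|_{C^N}
\end{equation}
whenever $\LL f=0$ and $v$ is supported in $V$.

Since $n\ge4$, there is $p\in\{1,\dots,n-3\}$ with $q=p+1$ or $q=n-p$. Let $j\ge N$ be large with $p_j=p$, and take $c,\xi,\theta,\Gamma$ from Lemma \ref{Phi}. From now on, constants are independent of $j$.

Let $\beta$ be the $(n-p-1)$-form obtained by mollifying $\Gamma$ at scale $1/\xi$. Thus $\int a\wedge\beta$ is an average of the integrals of $a$ over translates of $\Gamma$ by vectors of length less than $1/\xi$. Up to sign, $d\beta$ is the mollification of $\partial\Gamma$. Properties (i) and (iii) give
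\begin{gather*}
|\partial^\alpha\beta|\le C_\alpha\xi^{n+|\alpha|}e^{\sqrt\xi},\qquad
|\partial^\alpha d\beta|\le C_\alpha\xi^{n+|\alpha|+1},\\
|\Phi-c|\le C/\xi\ \text{ on }\supp\beta,\qquad
\Big|\int d\theta\wedge\beta\Big|=\Big|\int\theta\wedge d\beta\Big|=\xi^j .
\end{gather*}

Let $\zeta=Z-ic$. Fix a cut-off $\eta(x)$, equal to $1$ near $0$, such that $\supp\eta\times\{0\}\subset V$. Take
$$\begin{array}{lll}
f=e^{i\xi\zeta}\,d\theta,& v=\eta\,e^{-i\xi\zeta-\xi\zeta^2}\beta&\text{ if }q=p+1,\\[2pt]
f=e^{-i\xi\zeta}\,d\beta,& v=\eta\,e^{i\xi\zeta-\xi\zeta^2}\theta&\text{ if }q=n-p .
\end{array}$$
By (\ref{chain}), $\LL f=0$. For large $j$, the form $v$ is supported in $V$.

Over $\supp\beta$ we have $|e^{-i\xi\zeta}|\le C$ and $|e^{-\xi\zeta^2}|\le Ce^{-\xi x^2}$. Over $\supp\theta$ we have
$$|e^{i\xi\zeta}|\le e^{-\xi(\Phi-c)/2},\qquad|e^{i\xi\zeta-\xi\zeta^2}|\le e^{-\xi(\Phi-c)/2-\xi x^2}.$$
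The terms of $\LL v$ that contain a derivative of $\eta$ are thus $O(e^{-\delta\xi})$ in $C^N$ for a fixed $\delta>0$. The remaining terms involve only $d\beta$ or $d\theta$. Using (ii), we get in both cases
$$\|f\|_{C^N}+\|\LL v\|_{C^N}\le C\xi^{N+n+1}.$$

On the other hand, for $t\in\supp\beta$, Cauchy's theorem gives
$$\int\eta(x)e^{-\xi\zeta^2}dx=\sqrt{\pi/\xi}+O(e^{-\delta\xi}).$$
So the left side of (\ref{apriori}) equals $\sqrt\pi\,\xi^{j-1/2}+o(1)$, while the right side is at most $C\xi^{2(N+n+1)}$. This is impossible for large $j$. $\square$

\subsection{Proof of the main result}

Assume (b). If $\mathcal C$ is quasianalytic, the slabs of $\Phi$ form a definable family by Section \ref{DC}, and Lemma \ref{omin} applies. If $n\le3$ or $q\in\{1,n\}$, the positive members of $\{q-1,q\}$ lie in $\{1,n-1,n\}$, and Lemma \ref{easy} applies. In both cases Proposition \ref{suff} gives (a).

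Assume now that $n\ge4$ and that $\mathcal C$ is not quasianalytic. If $\mathcal C=C^\infty$, replace it by any non-quasianalytic $C^M$. The fibres of $Z=x+i\Phi(t)$ in $(-2^{-j},2^{-j})\times Q_j$ are the level sets of $\Phi$ in $Q_j$. Lemma \ref{Phi} and Proposition \ref{fail} therefore give the last assertion of the theorem. In particular $(P_{q-1})$ holds for every $q$, and (a) fails for $2\le q\le n-1$. $\square$

\section{Applications}\label{sec4}

\subsection{Gevrey and logarithmic classes}

The Denjoy--Carleman criterion turns Theorem \ref{main} into explicit thresholds.

\begin{cor}
Let $n\ge4$ and $2\le q\le n-1$. Treves' conjecture in degree $q$ holds in the Gevrey class of order $s\ge1$ if and only if $s=1$. For $M_k=\prod_{i=1}^k\log^a(e+i)$ with $a\ge0$, it holds in $C^M$ if and only if $a\le1$.
\end{cor}

The fibres in the counterexamples are contractible. So the conjecture cannot be repaired by including singular fibres, by changing the coefficients, or by replacing homology with homotopy.

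\subsection{The degrees with a polynomial Poincar\'e lemma}

The construction also shows that Lemma \ref{easy} is optimal.

\begin{cor}
Let $1\le p\le n$. The family of all compact subsets of $\bar B_{1/2}$ is tame in degree $p$ if and only if $p\in\{1,n-1,n\}$.
\end{cor}
\textbf{Proof}: let $2\le p\le n-2$, and take $j$ large with $p_j=p-1$. In Lemma \ref{Phi}, let $S$ be the union of the simplices of $\Gamma$, and let $\eps=1/\xi$. Then $\|d\theta\|_{C^j(S^\eps)}\le C\xi$. If $du=d\theta$ on $S$, Stokes' theorem gives $\int_{\partial\Gamma}u=\xi^j$, and hence $\sup_S|u|\ge\xi^{j-1}$. Letting $j\to\infty$ rules out tameness. $\square$

\appendix
\section{Appendix}

\subsection{Poincar\'e lemmas with bounds}\label{appP}

\textbf{Proof of Lemma \ref{easy}}: all cut-offs below have $k$-th derivatives $O(\eps^{-k})$. Let $\kappa$ be equal to $1$ on $S^{\eps/3}$ and supported in $S^{2\eps/3}$. For $p=n$, take $Tg=\HH(\kappa g)$.

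For $p=1$, cover $S^{\eps/4}$ by $O(\eps^{-n})$ balls of radius $\eps/2$ centred on $S$. On each component of their union, take the primitive of $g$ that vanishes at a chosen centre. Integration along chains of balls bounds it by $C\eps^{1-n}\sup|g|$, and its derivatives are given by $g$. Multiply it by a cut-off that equals $1$ near $S$ and is supported in $S^{\eps/4}$.

For $p=n-1$, cover $\supp d\kappa$ by $O(\eps^{-n})$ balls $B(a_i,\eps/24)$ centred on it. A partition of unity splits $d\kappa\wedge g$ into $n$-forms $\sigma_i$ supported in $B(a_i,\eps/12)$. If $g=dw$, then $d\kappa\wedge g=-d(d\kappa\wedge w)$. So this form has integral zero over each component of $\bigcup B(a_i,\eps/12)$.

Choose a spanning forest in the intersection graph of these balls. For each edge, fix a bump $n$-form of integral $1$, supported in a ball of radius $\eps/24$ about a common point of the two balls. Starting at the leaves, transfer multiples of these forms along the edges. This leaves $\sum\sigma_i$ unchanged and makes every $\int\sigma_i$ zero. The new $\sigma_i$ are supported in $B(a_i,\eps/8)$, are linear in $g$, and have polynomial bounds.

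The compactly supported Poincar\'e lemma, rescaled from the unit ball, gives $\sigma_i=d\nu_i$ with $\nu_i$ supported in $B(a_i,\eps/6)$. The forms $\nu_i$ are again linear in $g$, with polynomial bounds. These balls miss $S$. So $\kappa g-\sum\nu_i$ is closed on $\R^n$ and equals $g$ on $S$. We take $Tg=\HH(\kappa g-\sum\nu_i)$. $\square$

\medskip
\noindent\textbf{Proof of Lemma \ref{omin}}: the closed neighbourhoods $Y$ of radius at most $1/2$ of the non-empty members of $\SS$ form a definable family. We apply definable triviality and triangulation (\cite{vdD}, Chapters 8 and 9). They give a definable family of homeomorphisms $h:\Pi\to Y$, where $\Pi$ belongs to a finite list of compact polyhedra in Euclidean spaces.

For each $\Pi$, fix a compact neighbourhood $O$ with smooth boundary and a Lipschitz retraction $\pi$ of a neighbourhood of $O$ onto $\Pi$. Let $\ell\geq1$ be a common Lipschitz constant. Choose $\eta_0>0$ so that $\Pi^{2\eta_0}\subset O$ and $\pi$ is defined on $O^{2\eta_0}$, for every $\Pi$. Hodge theory with absolute boundary conditions provides a linear operator $G$ on $O$, continuous for the $C^\infty$ topology, with $dGa=a$ for every exact $a$.

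Say that $(Y,\eps,\delta)$ is \emph{good} if there is $\eta\in[\delta,\eta_0]$ such that
\begin{align*}
|a-a'|\le2\ell\eta&\ \Longrightarrow\ |h(a)-h(a')|\le\eps/4&&(a,a'\in\Pi),\\
|t-t'|\le4\delta&\ \Longrightarrow\ |h^{-1}(t)-h^{-1}(t')|\le\eta&&(t,t'\in Y).
\end{align*}
Let $\delta(\eps)$ be the supremum of the $\delta<\eps/8$ with this property: every non-empty $S\in\SS$ admits a $Y$ with $S\subset Y\subset\overline{S^{\eps/2}}$ and $(Y,\eps,\delta)$ good.

The family $\SS$ is totally bounded in the Hausdorff distance. So for fixed $\eps$, finitely many sets $Y$ suffice to satisfy the inclusions. Uniform continuity then gives $\delta(\eps)>0$. The function $\delta(\eps)$ is definable, so $\delta:=\delta(\eps)/2\ge\eps^N$ for small $\eps$.

Given $S$, take such a $Y$ and the corresponding $\eta$. Let $\nu:\R^n\to Y$ be a measurable choice of nearest point. Let $\alpha$ be the mollification of $h^{-1}\circ\nu$ at scale $\delta$, and let $\beta$ be the mollification of $h\circ\pi$ at scale $\eta$. Their $k$-th derivatives are $O(\delta^{-k})$. On $O$ we have $|\beta-h\circ\pi|\le\eps/4$, so $\beta(O)\subset S^\eps$. For $t\in Y^\delta$, goodness gives
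$$|\alpha(t)-h^{-1}\nu(t)|\le\eta,\qquad|\beta\alpha(t)-\nu(t)|\le\eps/4 .$$
Thus $\alpha(t)\in O$, and the segment from $\beta\alpha(t)$ to $t$ lies in $S^\eps$.

Let $H$ be the homotopy operator of these segments. If $g$ is exact on $S^\eps$, then $\beta^*g$ is exact on $O$, and
$$g=\alpha^*\beta^*g+dHg=d(\alpha^*G\beta^*g+Hg)\qquad\text{on }Y^\delta .$$
We obtain $Tg$ by multiplying this primitive by a cut-off that equals $1$ near $Y$ and is supported in $Y^\delta$. Each operation costs a fixed power of $\delta^{-1}$ in a given $C^k$ norm. $\square$

\subsection{A periodic hypersurface with hyperbolic monodromy}\label{appM}

\textbf{Proof of Lemma \ref{model}}: homology is taken with real coefficients. The figure-eight knot is the binding of an open book on $S^3$. Its page $\Sigma$ is a torus with one hole, and its monodromy has eigenvalues $\lambda^{\pm1}$ on $H_1(\Sigma)$.

Choose a smooth map $\varpi$ from $S^3$ to the closed unit disc as follows. Its argument is the angle of the open book. Its modulus is $1$ outside a tube around the knot; inside, it depends only on the radial coordinate and vanishes only on the knot. Lift the angular vector field so that the lift is the rotation in the tube. Its time-$2\pi$ map $\phi$ is the identity in the tube, preserves $\varpi$, and induces the monodromy on $\Sigma=\varpi^{-1}([0,1])$.

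Composing $\varpi$ with a suitable function gives a smooth $\phi$-invariant $b\ge0$ with zero set $\Sigma$. Remove a point of the open tube that is not on $\Sigma$. Then $\phi$ becomes a diffeomorphism of $\R^3$, supported in a closed ball $B\supset\Sigma$.

Write $y=(y',u,w)\in\R^3\times\R^{p-1}\times\R^{n-3-p}$, and let $\phi$ act on $y'$. Let $e(y')$ and $e'(u)$ be smooth, proper and non-negative, vanishing exactly on $B$ and on the closed unit disc $D^{p-1}$ respectively. The function
$$E=b(y')(|u|^2-1)^2+e(y')+e'(u)+|w|^2$$
is proper and $\phi$-invariant. Its zero set is
$$X=(\Sigma\times D^{p-1})\cup(B\times\partial D^{p-1}),$$
which is $\Sigma$ when $p=1$. There are $\phi$-equivariant isomorphisms
$$H_p(X)\cong H_{p+1}\big((B,\Sigma)\times(D^{p-1},\partial D^{p-1})\big)\cong H_2(B,\Sigma)\cong H_1(\Sigma).$$

Let $N=\{E\le c\}$ for a small regular value $c>0$. Since $X$ is a neighbourhood retract, $H_p(X)\to H_p(N)$ is injective. By Mayer--Vietoris in $\R^{n-1}$, the map $H_p(\partial N)\to H_p(N)$ is onto. So $\lambda^{\pm1}$ are eigenvalues of $\phi$ on $H_p(\partial N)$.

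Every orientation preserving diffeomorphism of Euclidean space is isotopic to the identity. So there is a smooth family $\phi_\sigma$ with $\phi_0=\mathrm{id}$ and $\phi_{\sigma+1}=\phi_\sigma\circ\phi$. Choose $\delta>0$ so that $[c-\delta,c+\delta]$ consists of regular values of $E$. Let $\vartheta$ be smooth and odd, with $\vartheta'>0$ on $(-\delta,\delta)$ and $\vartheta=\pm1$ elsewhere. Put
$$P_0(\sigma,y)=\vartheta\big(E(\phi_\sigma^{-1}y)-c\big).$$
This function is $1$-periodic in $\sigma$, and equals $1$ for $|y|\ge R$ if $R$ is large. Where $|P_0|<1$ we have $\nabla_yP_0\ne0$, and where $|P_0|=1$ we have $\partial_\sigma P_0=0$. So $P_0$ satisfies (a).

Condition (a) is open in the $C^1$ topology on the compact set $(\R/\mathbb Z)\times\bar B_{R+1}$. Choose $P$ of the required polynomial form so close to $P_0$ that the whole segment from $P_0$ to $P$ satisfies (a). The zero sets along this segment form a bundle over $(\R/\mathbb Z)\times[0,1]$. Hence $\lambda$ is an eigenvalue of $\tau^*$ on $H^p(W)\cong H^p(W_0)$.

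Let $\omega_0$ represent an eigenvector, so that $(\tau^*-\lambda)\omega_0=d\nu$. Split $\nu=\nu_++\nu_-$, with $\nu_+$ supported in $\sigma\ge0$ and $\nu_-$ in $\sigma\le1$. The locally finite sum
$$\zeta=\sum_{i\ge1}\lambda^{i-1}(\tau^{-i})^*\nu_+-\sum_{i\ge0}\lambda^{-i-1}(\tau^i)^*\nu_-$$
satisfies $(\tau^*-\lambda)\zeta=\nu$. Then $\omega=\omega_0-d\zeta$ satisfies (b). $\square$

\end{document}
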